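# Pleating coordinates for the Teichmüller space of any surface of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the projective class and the length of the bending lamination are global coordinates on the Maskit embedding of any Teichmüller space of finite type, and we find their range. The same invariants are coordinates for all geometrically finite Kleinian groups. Every pleating ray, rational or not, is a nonsingular real analytic arc along which length has nonzero derivative. We also show that a finitely generated Kleinian group is determined, within its quasiconformal deformation space, by the hyperbolic structure of its convex hull boundary.

## 1. Introduction

This paper extends the pleating coordinates of Keen and Series from the punctured torus to an arbitrary finite union of surfaces of finite type. In [KS1, KS2] they located a group $G_\mu$ in the Maskit embedding of the punctured torus by two invariants of its convex hull boundary: the projective class $\mathrm{pl}(\mu)$ of the bending lamination, and a normalized length $PL(\mu)$. The treatment of irrational rays was completed in [KS4], which also covers quasifuchsian punctured torus groups.

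We prove that these invariants, one pair for each bent boundary component, are coordinates on the non-Fuchsian part of the deformation space of any geometrically finite group (Theorem 6). For a Maskit embedding of complex dimension $d$ this gives an embedding in $\mathbf R^{2d-1}\times\mathbf R^+$. We determine its image, which is the whole space only when $d=1$.

Throughout, $G$ is a finitely generated, torsion free, nonelementary Kleinian group with regular set $\Omega\ne\emptyset$ and limit set $\Lambda$. The set $\Lambda$ has zero area [Ag, CG, Ca]. Put $S=\Omega/G$, and let $\mathcal T$ be its Teichmüller space, of complex dimension $d$. The quasiconformal deformations $G_\mu$ of $G$, marked up to isotopy, form a complex manifold $\mathcal D$, which the conformal boundary identifies with $\mathcal T$.

The convex hull boundary of $G_\mu$ gives a hyperbolic structure $m(\mu)\in\mathcal T$ and a compactly supported bending lamination $\beta(\mu)\in ML(S)$ [EM]. Both are continuous in $\mu$ [KS3]. We write $\mathcal D^*$ for the set of $\mu$ whose limit set does not lie in a circle, $\ell_\lambda$ for the length function of a measured lamination $\lambda$, and $\iota$ for intersection number.

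In higher dimensions, lengths were known to be coordinates when the bending locus is a fixed system of closed curves. This is the theorem of Choi and Series [CS], which underlies the study of rational rays by Series [Se] and Maloni [Ma]. Its proof uses cone manifolds and does not apply to irrational laminations. Theorem 5 removes this restriction.

Dular and Schlenker [DS1] and Dular [D1, D2] proved that the full bending measure determines a non-Fuchsian geometrically finite group, and we rely on this from §4 onward. For convex cocompact groups, Dular and Schlenker [DS2] also proved infinitesimal rigidity, and Thurston's conjecture that $m$ is a homeomorphism. That hypothesis excludes every group in a Maskit embedding. Theorems 2 and 3 establish these statements for all finitely generated groups, allowing both cusps and degenerate ends.

Our basic tool is a fixed point count on convex surfaces. This count, with the fact that its total is generically two, appears in work of Luo, Luo, Rao and Zhao [LLRZ, §3], who use it to prove a rigidity theorem for convex sets. In §2 we apply their method to limit sets. In §3 we develop an infinitesimal version, on which the pleating coordinates rest.

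## 2. Normal points

We use the Klein model, so that $\mathbf H^3$ is the open unit ball of $\mathbf R^3$ and geodesics are straight. The words *normal* and *tangential* refer to the hyperbolic metric, and $|pq|$ denotes hyperbolic distance.

Let $C\subset\mathbf H^3$ be a closed convex set of dimension at least two, with boundary $\Sigma$ and ideal boundary $\Lambda$. Then $\widehat\Sigma=\Sigma\cup\Lambda$ is a sphere. (If $C$ is planar, $\Sigma$ means its double.) The nearest point retraction $r$ extends to a continuous map of degree one from the sphere at infinity to $\widehat\Sigma$, which is the identity on $\Lambda$. At distance at least $\delta$ from $C$, it multiplies lengths of paths by at most $1/\cosh\delta$ [EM].

A *field* is a continuous map $U:\widehat\Sigma\to\mathbf R^3$. Where $U(p)\neq0$, let $e(p)$ be the point at which the ray from $p$ in the direction $U(p)$ leaves the closed ball. Call $p\in\Sigma$ a *normal point* of $U$ if this ray is an outward normal to $C$, that is, if $r(e(p))=p$.

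Call $U$ *short at* $p$ if, for some $t>0$, the map $q\mapsto q+tU(q)$ is 1-Lipschitz from a neighborhood of $p$ in $\Sigma$, with its path metric, into $\mathbf H^3$. If $U$ vanishes nowhere, $\deg U$ is the degree of $U/|U|$.

**Lemma.** (a) *A normal point at which $U$ is short is an isolated fixed point of $r\circ e$ of index $+1$. In particular, every field close enough to $U$ has a normal point nearby.*

(b) *Suppose that $U$ vanishes nowhere, points strictly into the ball along $\Lambda$, and is short at each normal point. Then it has exactly $1+\deg U$ normal points.*

*Proof.* (a) Let $p$ be the point and put $F(q)=q+tU(q)$. For $q$ near $p$, slide $e(q)$ back along its ray to $F(q)$. The sliding point stays outside $C$, and it retracts to $q$ exactly when $q$ is a normal point. This deforms $r\circ e$ to $r\circ F$ without changing the fixed points.

Next slide $F(q)$ along a geodesic to $F(p)$, and apply $r$. Since $F$ is 1-Lipschitz and $F(p)$ is at positive distance from $C$, all the resulting maps $T$ satisfy
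$$\operatorname{dist}_\Sigma(T(q),p)\le c\,\operatorname{dist}_\Sigma(q,p)$$
near $p$, for a fixed $c<1$. So $p$ is their only fixed point there. The last map is constant, and hence the index is $+1$.

(b) The map $r\circ e$ is continuous on $\widehat\Sigma$ and has no fixed point on $\Lambda$. Moving the initial points of the rays to the origin shows that $\deg e=\deg U$. Now apply (a) and the Lefschetz formula. ∎

We shall twice use the following facts [AIM]. Quasiconformal maps, and vector fields with bounded $\bar\partial$-derivative, lie in $W^{1,p}_{\rm loc}$ for some $p>2$. Any continuous map of the plane in that class sends null sets to null sets.

**Theorem 1.** *Let $C_0,C_1$ be convex sets as above. Let $F:\widehat\Sigma_0\to\widehat\Sigma_1$ be an orientation preserving homeomorphism that maps $\Sigma_0$ onto $\Sigma_1$ and preserves lengths of paths. Suppose that $\Lambda_0$ has zero area and that $F|_{\Lambda_0}$ is the restriction of a quasiconformal map $f$ of the sphere. Then $F$ is induced by an orientation preserving isometry of $\mathbf H^3$.*

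*Proof.* Let $g\in PSL(2,\mathbf C)$. Consider the field $U_0(p)=gF(p)-p$ on $\widehat\Sigma_0$, and the opposite field $U_1(gF(p))=p-gF(p)$ on $g\widehat\Sigma_1$. Call $p$ a *match* for $g$ if $p$ is a normal point of $U_0$ or $gF(p)$ is a normal point of $U_1$. Both fields are short, with $t=1$. Hence matches persist under small changes of $g$.

If $gF(p)\neq p$ for all $p\in\widehat\Sigma_0$, part (b) of the Lemma applies to both fields. Since $\deg U_1=-\deg U_0$, they have two normal points between them.

Such $g$ are dense. Indeed, take a coordinate $z$ with $\infty\notin\Lambda_0\cup g\Lambda_1$. The function $gf(z)-z$ takes a null set of values on $\Lambda_0$. After composing $g$ with a small translation, there is therefore no fixed point on $\Lambda_0$, and this is an open condition. The set of $g$ for which there is a fixed point on $\Sigma_0$ is a locally Lipschitz image of $\Sigma_0\times SO(3)$, so it is null. We conclude that *no $g$ has three matches*.

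Suppose that $|p_1p_2|\ne|F(p_1)F(p_2)|$ for some $p_1,p_2\in\Sigma_0$. Choose $p_3\in\Sigma_0$ at positive distance from both, and put $q_j=F(p_j)$. Choose unit speed outward normal rays $p_j(s)$ and $q_j(s)$ at these six points. Write $s^\pm=\max(\pm s,0)$, and for $(s_1,s_2,s_3)\in\mathbf R^3$ set
$$\delta_{jk}=|p_j(s_j^+)\,p_k(s_k^+)|-|q_j(s_j^-)\,q_k(s_k^-)|.$$
Normal rays from distinct points have distinct endpoints, so $\delta_{jk}=s_j+s_k+O(1)$. Thus $(\delta_{12},\delta_{13},\delta_{23})$ differs by a bounded map from a linear automorphism of $\mathbf R^3$. By Brouwer's theorem it has a zero.

At this zero the two triples are congruent, so some $g$ carries $q_j(s_j^-)$ to $p_j(s_j^+)$ for all $j$. We may take $g$ to be the identity. Then $p_j$ is a match whenever $s_j\neq0$, and $p_j=q_j$ otherwise. By the choice of $p_1,p_2$ we may assume that $s_1\ne0$.

If exactly one $s_j$ vanishes, a small isometry taking $q_j$ to $p_j(\epsilon)$ creates a third match while the other two persist.

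If $s_2=s_3=0$, convexity shows that $|p_2(\epsilon)\,p_3|$ and $|q_2\,q_3(\epsilon')|$ increase strictly with $\epsilon$ and $\epsilon'$, from the same initial value. They are therefore equal for some arbitrarily small $\epsilon,\epsilon'>0$. A small isometry taking $(q_2,q_3(\epsilon'))$ to $(p_2(\epsilon),p_3)$ creates matches at $p_2$ and $p_3$ while the first persists.

In every case we obtain three matches, which is impossible. Hence $F$ preserves distances in $\mathbf H^3$, and the theorem follows. ∎

**Theorem 2.** *For every $G$, the map $m:\mathcal D\to\mathcal T$ is a homeomorphism.*

*Proof.* Suppose that $m(\mu_0)=m(\mu_1)$. Let $f$ be a quasiconformal conjugacy between the two groups that respects the markings. The marked isometry of the convex core boundaries lifts to an equivariant path isometry $F:\Sigma_0\to\Sigma_1$ of the convex hull boundaries. Extend $F$ by $f$ on $\Lambda_0$.

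To check continuity, cover $\Sigma_0$ by a locally finite family of translates of finitely many pieces, each compact or a flat horodisk at a cusp. Let $p_n\in\Sigma_0$ tend to $\xi\in\Lambda_0$. After passing to a subsequence, there are two cases.

- The $p_n$ lie in one horodisk. Then $\xi$ is its base point, and $F(p_n)$ tends to the base point $f(\xi)$ of its image.
- The $p_n$ lie in distinct translates $\gamma_nK$ of one piece. Then the Euclidean diameters of $\gamma_nK$ and $F(\gamma_nK)$ tend to zero. Hence $\gamma_n(0)\to\xi$, so $f\gamma_nf^{-1}(0)\to f(\xi)$, and so $F(p_n)\to f(\xi)$.

Thus $F$ is a homeomorphism, and Theorem 1 gives $\mu_0=\mu_1$.

Bridgeman and Canary [BC2, Theorem 1.2] bound the Teichmüller distance between the conformal boundary and $m(\mu)$ in terms of a lower bound for the injectivity radius of the convex hull boundary in $\mathbf H^3$. That radius is at least half the length of the shortest closed geodesic of $m(\mu)$. Hence $m$ is proper. A proper continuous injection between connected manifolds of equal dimension is a homeomorphism. ∎

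## 3. Bending

We work on each component of $S$ and take products. Regard $\mathcal T$ as the Fuchsian locus in quasifuchsian space $QF$. If $H=T_m\mathcal T$, then $T_mQF=H\oplus iH$.

Let $\mathcal R$ be the manifold of conjugacy classes of nonelementary representations of the surface groups that are parabolic at the punctures. It has complex dimension $2d$ and carries Goldman's holomorphic symplectic form $\omega$ [Go, GHJW]. Restriction to the boundary is a holomorphic map $h:\mathcal D\to\mathcal R$.

We recall the bending construction [EM, Ko]. Fix $m$, with universal cover $\mathbf H^2$. A representation $\rho\in QF$ has a boundary map $\xi_\rho:\partial\mathbf H^2\to\widehat{\mathbf C}$. For a geodesic $l\subset \mathbf H^2$, let $R_\rho(l)$ be the unit infinitesimal rotation about the geodesic with endpoints $\xi_\rho(\partial l)$. For $\nu\in ML(S)$, and a base point $p_0$ off its leaves, put
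$$E_\rho(p)=\prod_l\exp\big(R_\rho(l)\,d\nu(l)\big),\qquad B_\nu(\rho)(\gamma)=E_\rho(\gamma p_0)\,\rho(\gamma).$$
The ordered product runs over the leaves crossing $[p_0,p]$, coherently oriented, and is a limit of finite products. It involves only a compact segment, so cusps play no role.

The representation $B_\nu(\rho)$ is holomorphic in $\rho$ and jointly continuous in $(\nu,\rho)$. It satisfies
$$B_{\beta(\mu)}(m(\mu))=h(\mu).\tag{1}$$
Write $D:H\oplus iH\to T\mathcal R$ for the derivative of $B_\nu$ at $m$. By Cauchy's estimates it is continuous in $(\nu,m)$. If $\nu$ is a multicurve, $B_\nu$ is a complex twist and preserves $\omega$ [Go]. By continuity, $D$ is symplectic, and hence invertible, for every $\nu$ with $B_\nu(m)\in\mathcal R$.

**Theorem 3.** *Let $\mu\in\mathcal D^*$, and let $D$ be the derivative of $B_{\beta(\mu)}$ at $m(\mu)$. If $v\in T_\mu\mathcal D$ and $dh(v)$ lies in $D(H)$ or in $D(iH)$, then $v=0$.*

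In other words, no nonzero deformation fixes the bending to first order. The use of multiplication by $i$ to turn such a deformation into an isometric one goes back to Bonahon [Bo]. Equivariant fields of logarithmic growth, like the one below, were used for smooth boundaries by Schlenker [Sc].

*Proof.* We may assume that $G=G_\mu$ and, replacing $v$ by $iv$ if necessary, that $dh(v)=D(ia)$ with $a\in H$. Represent $v$ by a vector field $V$ on the sphere with bounded $\bar\partial V$. The variation of $G$ is the cocycle of Killing fields $u_\gamma=V-\gamma_*V$. It suffices to show that $u$ is a coboundary [Kr].

Let $\Sigma$ be the convex hull boundary. Complete the bending locus to a maximal lamination of $\Sigma/G$. The lifts of its complementary open ideal triangles will be called *plaques*. They have full measure in $\Sigma$.

**Step 1.** *There is a vector field $Y$ along $\Sigma$ with the following properties.*

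1. $Y-\gamma_*Y=u_\gamma$ for all $\gamma\in G$.
2. On each plaque $P$, the field $Y$ equals a Killing field $Y_P$.
3. Locally, $Y$ is $\frac34$-Hölder, and is a uniform limit of Lipschitz fields that are Killing on each plaque.

Place the universal cover $\mathbf H^2$ of one component of $\Sigma/G$ as the equatorial disk, and let $\mathbf k\in\mathbf R^3$ be the vertical unit vector. Take a holomorphic family of representations that is Fuchsian for real parameters and has velocity $a$. Let $\rho_t$ be its value at the parameter $it$, and write $E_t=E_{\rho_t}$, with $\nu=\beta(\mu)$.

The velocity of the boundary maps of $\rho_t$ is perpendicular to the equator, so it equals $\psi\mathbf k$ for a real function $\psi$. As the derivative of a holomorphic motion, it is Hölder with every exponent less than one.

Extend $\psi$ affinely over each leaf and plaque, and put $N=\psi\mathbf k$. The Killing fields normal to the equatorial disk restrict to the affine multiples of $\mathbf k$. Thus on each leaf or plaque, $N$ agrees with a Killing field that moves the ideal vertices as the boundary maps do.

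The map $p\mapsto E_0(p)p$ covers a component of $\Sigma$. Along it, define
$$Y(p)=\frac d{dt}\Big|_{t=0}E_t(p)\big(p+tN(p)\big).\tag{2}$$
If $p$ lies on a leaf $l$, then $p+tN(p)$ lies on the axis of $R_{\rho_t}(l)$ to first order. So (2) gives the same value from both sides of a leaf that carries an atom. Property 2 is clear.

Formula (2) is linear in $\psi$ and makes sense for every continuous $\psi$ on the circle. We claim that on a compact disk $K\ni p_0$,
$$\|Y\|_\infty\le c\|\psi\|_\infty,\qquad \|Y\|_{\rm Lip}\le c\|\psi\|_{\rm Lip},\tag{3}$$
where the Lipschitz norms include the supremum. The first bound holds because the leaves meeting $K$ have finite mass, so that $E_0$ is bounded and $\dot E=O(\|\psi\|_\infty)$.

For the second bound, note that an inscribed triangle meeting $K$ has a side whose Euclidean length is bounded below. By the law of sines, the sine of the opposite angle is bounded below too. So the affine interpolant of $\psi$ on this triangle has gradient $O(\|\psi\|_{\rm Lip})$. The values of $N$ at two points depend only on the two leaves or plaques containing them, and can be computed from a finite ideal triangulation. Hence $N$ has Lipschitz norm $O(\|\psi\|_{\rm Lip})$ on $K$.

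If $\nu$ is replaced by finitely many of its leaves, with bounded total weight, then $Y$ is continuous, and $E_0,\dot E$ are constant between these leaves. This gives the second bound with a uniform constant. Passing to the limit of finite products proves (3).

Mollifying $\psi$ at scale $\delta$ changes it by $O(\delta^{3/4})$ and gives it Lipschitz norm $O(\delta^{-1/4})$. Property 3 now follows from (3).

By construction, $Y$ is equivariant for the cocycle tangent to $B_\nu(\rho_t)$. By hypothesis this cocycle is cohomologous to the restriction of $u$. After adding a Killing field to $Y$, the two are equal. Then $Y$ descends to the component of $\Sigma$, and property 1 defines it on the translates of that component. Do this for each component of $\Sigma/G$.

**Step 2.** *The field $Y$ extends continuously to $\widehat\Sigma$, with $Y=V$ on $\Lambda$.*

Let $\operatorname{ex}V$ be the visual extension of $V$ [Mc, Appendices A and B]. It is continuous on the closed ball. The operator $\operatorname{ex}$ commutes with isometries and reproduces Killing fields. Hence $Y-\operatorname{ex}V$ is $G$-invariant, and its hyperbolic norm is bounded away from the cusps of $\Sigma/G$.

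Each cusp is covered by the closed spikes of finitely many plaques $P$ with a parabolic vertex $\xi$. We have $Y_P(\xi)=V(\xi)$, since both are the velocity of the parabolic fixed point. Put $\xi=\infty$ in the upper half space. Then $(V-Y_P)(z)=O(|z|\log|z|)$ as $z\to\infty$. Averaging against visual measure shows that $\operatorname{ex}(V-Y_P)$ has hyperbolic norm $O(\log y)$ at large height $y$ in the spike.

A point at that height is at distance at least $\log y-c$ from the orbit of the origin. Therefore $Y-\operatorname{ex}V$ has hyperbolic norm at most $c(1+|0p|)$ at every $p\in\Sigma$. Its Euclidean norm is at most $2\exp(-|0p|)$ times this, and so tends to zero at $\Lambda$.

**Step 3.** *If $W$ is a Killing field, the tangential part of $Y-W$ has at most two isolated zeros in the union of the plaques.*

Suppose there are three. On a plaque, the tangential part is a Killing field of the plane. An isolated zero is thus a center of rotation, has index one, and persists under small perturbations.

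We may perturb $W$ so that $Z=Y-W$ vanishes nowhere on $\widehat\Sigma$. On $\Lambda$ this is achieved by adding a small infinitesimal translation, because $V-W$ takes a null set of values there, and it is an open condition. By property 3, the Killing fields that agree with $Y$ at some point of $\Sigma$ form a set of Hausdorff dimension at most $\frac83+3<6$.

Let $x$ be the position vector, and put $U_\pm=\pm Z-\epsilon x$ for a small $\epsilon>0$. These fields vanish nowhere and have degrees $\pm\deg Z$. They point strictly inward along $\Lambda$, where $Z$ is tangent to the sphere. Hence there is a compact set $K\subset\Sigma$ whose interior contains all normal points of all fields sufficiently close to $U_\pm$.

The *strain* of a Lipschitz field $U$ is the form $\langle\nabla_XU,X\rangle$ on vectors $X$ tangent to $\Sigma$. It is defined almost everywhere. Killing fields have zero strain. The field $-x$ has strain at most $-|X|^2$, because a Euclidean homothety of ratio $\kappa<1$ about the origin multiplies the Klein length element by at most $\kappa$.

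Fix a finite Lipschitz partition of unity $\chi_j$ near $K$. By property 3, there is a field $Z'$ within $\delta$ of $Z$ on $\widehat\Sigma$ that equals $\sum\chi_jZ_j$ on $K$. Here each $Z_j$ is Lipschitz, lies within $\delta$ of $Z$, and has zero strain almost everywhere. Since $\sum d\chi_j=0$, the strain of $Z'$ on $K$ is $O(\delta)$.

For small $\delta$, the fields $U'_\pm=\pm Z'-\epsilon x$ therefore have strain at most $-\frac\epsilon2|X|^2$ on $K$. For small $t$, the Lipschitz maps $q\mapsto q+tU'_\pm(q)$ then have derivative of norm at most one almost everywhere on $K$. So $U'_\pm$ are short at all their normal points. By the Lemma, they have
$$(1+\deg Z)+(1-\deg Z)=2$$
normal points between them.

On the other hand, at each of our three zeros $Z$ is a nonzero normal vector, so one of $\pm Z$ points outward. If $\epsilon$ and $\delta$ are small, the tangential part of the corresponding $U'_\pm$ has a zero nearby, and this zero is a normal point. This gives three normal points, a contradiction.

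**Step 4.** *The cocycle $u$ is a coboundary.*

Choose points $p_1,p_2,p_3$ in plaques $P_1,P_2,P_3$ that lie in three different planes. Each point lies strictly on the inner side of the other two planes.

Suppose that a Killing field is normal at all three points, with outward components $c_j$. Since it preserves $|p_jp_k|$, a combination of $c_j$ and $c_k$ with positive coefficients vanishes, for each pair $j\neq k$. This forces all $c_j=0$. The field then vanishes at three noncollinear points, and so is zero. By counting dimensions, there is a Killing field $W$ for which the tangential part of $Y-W$ vanishes at all three points.

None of these three zeros is isolated. For suppose that $p_1$ is, and add to $W$ a small generic multiple of the rotation about the line $p_2p_3$. This line is transverse to the planes of $P_2$ and $P_3$, so $p_2$ and $p_3$ become isolated zeros. The zero at $p_1$ persists, contrary to Step 3.

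Thus $Y_{P_j}-W$ is normal along the whole plane of $P_j$. Equivalently, the Killing field $i(Y_{P_j}-W)$ preserves that plane.

Identify $\mathfrak{sl}_2\mathbf C$ with $\mathfrak{so}(3,1)$. Let $n_P\in\mathbf R^{3,1}$ be the outward unit normal to the plane of $P$, and put $n'_P=(iY_P)n_P$. We have shown that $n'_{P_j}=(iW)n_{P_j}$.

The vectors $n_P$ span $\mathbf R^{3,1}$, because $G$ is nonelementary and preserves no plane, and so acts irreducibly. In particular, any two plaques in different planes belong to a triple as above. Hence
$$\langle n'_P,n_{P'}\rangle+\langle n_P,n'_{P'}\rangle=0$$
for all plaques $P,P'$. (For coplanar plaques both terms vanish.) Choosing a basis among the $n_P$, we obtain a single $A\in\mathfrak{so}(3,1)$ with $n'_P=An_P$ for every $P$.

Property 1 says that $Y_{\gamma P}=u_\gamma+\gamma Y_P\gamma^{-1}$. Multiply by $i$ and apply both sides to $\gamma n_P$. This gives $iu_\gamma=A-\gamma A\gamma^{-1}$, as required. ∎

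## 4. Pleating rays

From now on $G$ is geometrically finite and $d\geq1$. Let $M$ be the compact manifold whose interior is $\mathbf H^3/G$. The rank one cusps determine a multicurve $\Pi$ in the nontoroidal part of $\partial M$, and its complement there is $S$. We use the following result, in which existence is due to Bonahon and Otal [BO] and Lecuire [Le], and the full statement to Dular [D2, Theorem B].

**Bending theorem.** *Count rank one cusps as closed leaves of weight $\pi$. Then the bending lamination gives a bijection from the non-Fuchsian geometrically finite structures on $M$, up to isotopy, to the measured laminations $\nu$ such that*

1. *every closed leaf has weight at most $\pi$;*
2. *$\iota(\nu,\partial A)$ has a positive lower bound over all essential annuli $A$;*
3. *$\iota(\nu,\partial E)>2\pi$ for every essential disk $E$.*

*The structure depends continuously on $\nu$, in the topology of strong convergence.*

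In particular, $\beta$ is a homeomorphism from $\mathcal D^*$ onto a set $\mathcal B\subset ML(S)$. This set consists of the $\nu$ whose closed leaves have weight less than $\pi$ and for which $\nu+\pi\Pi$ satisfies conditions 2 and 3. It is open, by invariance of domain.

Let $\lambda_1,\dots,\lambda_k\in ML(S)$ be linearly independent measures whose pairwise intersection numbers vanish. They might be disjoint curves, laminations on different components of $S$, or distinct ergodic measures on one minimal lamination. Put
$$\lambda(\theta)=\sum\theta_j\lambda_j,\qquad \Theta=\{\theta\in(\mathbf R^+)^k:\lambda(\theta)\in\mathcal B\},\qquad \mu(\theta)=\beta^{-1}(\lambda(\theta)).$$
The conditions above show that $\Theta$ is open and convex. Its image $\mathcal P=\mu(\Theta)$ is the *pleating variety* of the $\lambda_j$. When $k=1$ it is a *pleating ray*.

Let $\tau_\lambda\in H$ be the infinitesimal earthquake along $\lambda$, and write $\tau_j=\tau_{\lambda_j}$. The map $\lambda\mapsto\tau_\lambda$ is injective [Ke], and it is additive on laminations that do not cross. So the $\tau_j$ are linearly independent.

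The representation $B_{\lambda(\theta)}(\rho)$ is jointly holomorphic in $\theta$ and $\rho$. At a Fuchsian $\rho$, an imaginary increment of $\theta_j$ amounts to performing an earthquake before bending [EM]. With the appropriate sign convention for earthquakes, this gives
$$\frac{\partial}{\partial\theta_j}B_{\lambda(\theta)}(m)=D(i\tau_j).\tag{4}$$

**Theorem 4.** *The map $\theta\mapsto\mu(\theta)$ is a real analytic embedding of $\Theta$ in $\mathcal D$, and $m(\mu(\theta))$ is real analytic. In particular, every nonempty pleating ray is a nonsingular real analytic arc.*

*Proof.* Consider the analytic equation $B_{\lambda(\theta)}(m)=h(\mu)$ in the unknowns $(m,\mu)$. By (1), the pair $(m(\mu(\theta)),\mu(\theta))$ is a continuous solution.

The derivative in the unknowns is $(a,v)\mapsto Da-dh(v)$. It is injective by Theorem 3, and it maps between real spaces of dimension $4d$. The implicit function theorem shows that our solution is analytic.

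Differentiating the equation and using (4), we find
$$D\Big(\dot m+i\sum\dot\theta_j\tau_j\Big)=dh(\dot\mu).\tag{5}$$
Hence $\dot\mu=0$ implies $\dot\theta=0$. ∎

## 5. Pleating length

Put $\ell_j(\theta)=\ell_{\lambda_j}(m(\mu(\theta)))$. For closed curves, the next theorem is due to Choi and Series [CS], and the passage from a definite Jacobian to global injectivity is theirs.

**Theorem 5.** *On every pleating variety, the matrix $(\partial\ell_j/\partial\theta_l)$ is symmetric and negative definite. The lengths $(\ell_1,\dots,\ell_k)$ give a real analytic diffeomorphism from $\mathcal P$ onto an open subset of $\mathbf R^k$.*

The point of the proof is that all these matrices are restrictions of one nondegenerate form, which varies continuously even across pleating varieties.

*Proof.* Scale $\omega$ so that it is real on $H$ and Wolpert's duality reads $d\ell_\lambda=\omega(\tau_\lambda,\cdot)$ [Ke]. For $\mu\in\mathcal D^*$ put
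$$\mathcal L_\mu=D^{-1}dh(T_\mu\mathcal D)\subset H\oplus iH.$$
By Theorem 3, this is a complex subspace of dimension $d$ that meets $H$ only in zero. It depends continuously on $\mu$.

It is also isotropic, by the usual argument. Represent two deformations by closed $\mathfrak{sl}_2\mathbf C$-valued 1-forms on $M$. Since parabolics stay parabolic, we may choose the forms to vanish on the annuli around $\Pi$. On each cusp torus we may choose them to take values in the line of infinitesimal translations, on which the Killing form vanishes. The pairing $\omega$ is then a constant times the integral of their product over all of $\partial M$. This is zero by Stokes' theorem.

We may therefore write $\mathcal L_\mu=\{Jb+ib:b\in H\}$ for a real linear map $J$. Invariance under multiplication by $i$ gives $J^2=-1$. Isotropy shows that
$$Q_\mu(b,b')=\omega(b,Jb')$$
is symmetric and $J$-invariant. This form is nondegenerate and continuous in $\mu$, so its signature is constant on each component of $\mathcal D^*$.

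By (5), $\dot m=J\sum\dot\theta_l\tau_l$ along any pleating variety. Consequently
$$\partial\ell_j/\partial\theta_l=Q_\mu(\tau_j,\tau_l).\tag{6}$$

It remains to find one point in each component of $\mathcal D^*$ at which $Q$ is negative definite. Weighted pants decompositions are dense in $ML(S)$ and $\beta$ is open. So the component contains a point bent along a pants decomposition $\gamma_1,\dots,\gamma_d$, with angles $0<\theta^0_j<\pi$.

Raising the weights preserves conditions 2 and 3 of the bending theorem. Every point of the box $\prod[\theta_j^0,\pi]$ therefore gives a geometrically finite group. The translation length $\ell_j$ of $\gamma_j$ is continuous on the box, and vanishes exactly on the face $\theta_j=\pi$. By (6) and the symmetry of $Q$, there is a $C^1$ function $\Phi$ on the box with $d\Phi=\sum\ell_j\,d\theta_j$.

By Sard's theorem, choose a regular value $(\epsilon_1,\dots,\epsilon_d)$ of $(\ell_1,\dots,\ell_d)$ on the open box such that
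$$0<\epsilon_j<\min\{\ell_j(\theta):\theta_j=\theta_j^0\}.$$
The function $\Phi-\sum\epsilon_j\theta_j$ increases on moving inward from each face. It therefore has an interior maximum, which is nondegenerate by the choice of the $\epsilon_j$. This point lies in the given component of $\mathcal D^*$. There, by (6), $Q$ is negative definite on the $d$-dimensional span $H_0$ of the $\tau_{\gamma_j}$.

It is then negative definite on $JH_0$ as well. Since the curves are disjoint, $Q(b,Jb')=-\omega(b,b')=0$ for $b,b'\in H_0$. Hence $H$ is the $Q$-orthogonal sum of $H_0$ and $JH_0$, and $Q$ is negative definite.

The first assertion now follows from (6). Integrating along a segment in the convex set $\Theta$ gives
$$\sum_j(\theta_j-\theta_j')\big(\ell_j(\theta)-\ell_j(\theta')\big)<0\qquad(\theta\ne\theta').$$
So the length map is an injective analytic local diffeomorphism. ∎

## 6. The coordinates

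Let $S_1,\dots,S_k$ be the components of $S$ other than thrice punctured spheres, and let $\beta_j$ be the part of $\beta$ on $S_j$. Let $\mathcal D^\circ\subset\mathcal D^*$ be the open set on which no $\beta_j$ vanishes, so that their projective classes exist.

Choose, continuously, a normalized measure in each projective class that occurs. Write $\mathrm{pl}_j(\mu)$ for the class of $\beta_j(\mu)$. The *pleating length* $PL_j(\mu)$ is the length of its normalized measure in the metric $m(\mu)$.

The principal example is the *Maskit embedding* $\mathcal M$ of a connected surface $S_1$ with pants curves $\sigma_1,\dots,\sigma_d$. Here $G\cong\pi_1(S_1)$, the $\sigma_j$ are parabolic, and the rest of $S$ consists of thrice punctured spheres. In this case $\mathcal B$ is the set of laminations that meet every $\sigma_j$ and have no closed leaf of weight $\pi$ or more [BO, D1]. In particular $\mathcal M=\mathcal D=\mathcal D^\circ$. We use the normalized measures
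$$\Delta=\Big\{\lambda\in ML(S_1):\ \iota(\lambda,\sigma_j)>0\text{ for all }j,\ \ \sum_j\iota(\lambda,\sigma_j)=1\Big\}.$$
Dehn–Thurston coordinates show that $\Delta$ is homeomorphic to $\mathbf R^{2d-1}$. For the punctured torus this is the normalization of [KS1].

Define $L_0:\Delta\to[0,\infty)$ as follows. If $\lambda$ has no closed leaf, put $L_0(\lambda)=0$. Otherwise let $w$ be the largest weight of a closed leaf, and let $\lambda'$ be what remains after deleting the closed leaves of weight $w$. The bending theorem provides a cusp group $G^\lambda$ with bending lamination $\frac\pi w\lambda+\pi\Pi$. Let $L_0(\lambda)$ be the length of $\lambda'$ in $\mathbf H^3/G^\lambda$.

We can now state the main result.

**Theorem 6.** (a) *For every geometrically finite $G$, the map*
$$\mathcal D^\circ\to\prod_{j=1}^k\big(PML(S_j)\times\mathbf R^+\big),\qquad \mu\mapsto\big(\mathrm{pl}_j(\mu),PL_j(\mu)\big)_{j},$$
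*is a homeomorphism onto an open set.*

(b) *For every Maskit embedding, $(\mathrm{pl},PL)$ is a homeomorphism from $\mathcal M$ onto*
$$\{(\lambda,L)\in\Delta\times\mathbf R^+:\ L>L_0(\lambda)\}.$$
*Moreover, $L_0(\lambda)=0$ exactly when $\lambda$ has no closed leaf or is a multicurve with equal weights. The image is all of $\Delta\times\mathbf R^+$ if and only if $d=1$.*

*Proof.* (a) The map is continuous, because $m$, $\beta$ and the length pairing are. Two points with the same $\mathrm{pl}_j$ lie on the pleating variety of the corresponding normalized measures, and on this variety $PL_j=\ell_j$. So the map is injective by Theorem 5. Both sides are manifolds of real dimension $2d$, and invariance of domain applies.

(b) Fix $\lambda\in\Delta$. Its ray consists of the groups with bending $t\lambda$ for $0<t<t_1$, where $t_1=\pi/w$, or $t_1=\infty$ if there is no closed leaf. By Theorem 5, $PL$ is strictly decreasing in $t$. We find its limits at the two ends.

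As $t\to0$, the length of $\sigma_1$ in the metric $m$ tends to zero. For suppose that it stays above some $\epsilon>0$ along a sequence. The geodesic $\sigma_1$ on the pleated surface then lifts to a curve in $\mathbf H^3$ whose total curvature on each unit segment is at most $t(1+1/\epsilon)$. For small $t$ such a curve is a quasigeodesic. This is impossible, since it is invariant under a parabolic. As $\iota(\lambda,\sigma_1)>0$, the collar lemma now gives $PL\to\infty$.

Suppose that $t_1=\infty$. When the convex core boundary is incompressible, the length of the bending lamination is at most a universal constant times $|\chi(S)|$ [BC1]. This length is $t\cdot PL$, so $PL\to0$.

Suppose that $t_1<\infty$. By the bending theorem, the groups converge to $G^\lambda$ as $t\to t_1$. Brock [Br] proved that the length of the maximal realizable sublamination of $\lambda$ is continuous on the space of Kleinian surface groups. In $G^\lambda$ the deleted curves are parabolic, while $\lambda'$ is realized in the convex core boundary. Hence $PL\to L_0(\lambda)$, and this limit is positive unless $\lambda'=0$.

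This identifies the image and the zeros of $L_0$. If $d=1$, every lamination is a single curve or has no closed leaf, so $L_0\equiv0$. If $d\ge2$, pants decompositions with unequal weights are dense in $\Delta$, and $L_0$ is positive on each of them. ∎

Theorems 2 and 3 hold for geometrically infinite groups, but we have proved Theorems 4–6 only for geometrically finite ones. Their proofs use the bending theorem and the isotropy of $\mathcal L_\mu$, and both would have to be established in the presence of degenerate ends.
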